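# Interactive Coding for Quantum Networks: Optimal Overhead for Random Noise and Constant Rate for Adversarial Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interactive coding protects a distributed computation from channel noise. Classical protocols can be protected on every network, but for quantum protocols such coding theorems were known only for two parties.

In this work we consider synchronous quantum networks with $n$ parties, $m$ edges and maximal degree $\Delta$. All communication is noisy, and the parties initially share neither entanglement nor randomness.

We give an efficient scheme that simulates any quantum protocol on any network. Against random noise its overhead is $O(\log\Delta)$. Against an adaptive adversary that corrupts an $\varepsilon/m$ fraction of the qubits, for a small constant $\varepsilon$, its overhead is constant.

We also prove that the logarithmic overhead is necessary, already on the star and for arbitrarily long protocols. The worst-case overhead of quantum networks is therefore $\Theta(\log\Delta)$ in terms of the degree and $\Theta(\log n)$ in terms of the size. In contrast, classical protocols on the star need only $\Theta(\log n/\log\log n)$.

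## I. Introduction

Noise is especially harmful when the messages of a protocol are quantum. A classical party that suspects an error can resend a message or return to a saved state. A quantum party has no copy of either.

For classical protocols, Schulman [Sch96] showed that two parties can overcome noise with constant overhead. Rajagopalan and Schulman [RS94] extended this to networks with random noise, with an overhead of $O(\log(\Delta+1))$ that depends neither on the size of the network nor on the length of the protocol. Braverman, Efremenko, Gelles and Haeupler [BEGH18] later proved that the overhead of the $n$-party star is $\Theta(\log n/\log\log n)$. For adversarial noise, constant-rate schemes tolerate an $\Omega(1/m)$ fraction of errors [JKL15, HS16]. Gelles, Kalai and Ramnarayan [GKR21] gave the first efficient such scheme, against an oblivious adversary.

Quantum protocols were first treated by Brassard, Nayak, Tapp, Touchette and Unger [BNTTU19], who achieved constant overhead for two parties. Leung et al. [LNSTYY21] obtained rates close to one for two parties over large alphabets. For general networks, the best method we know of is to encode each message separately. For a $T$-round protocol this costs a factor $\Theta(\log(nT))$ against random noise. Against an adversary it tolerates only a fraction of errors that vanishes as $T$ grows.

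This leaves open whether a quantum network has a coding theorem at all, with overhead independent of $T$, and if so, what the right overhead is.

### A. Our Contributions

We answer both questions.

**Theorem 1.1** (Coding for quantum networks, informal). *Every $T$-round quantum protocol, on any network, can be simulated efficiently with error $\eta$*

1. *in $O(T\log(\Delta+1)+\log(n/\eta))$ rounds, if each qubit is corrupted independently with a small constant probability;*
2. *in $O(T+\log(n/\eta))$ rounds, if an adaptive adversary corrupts at most an $\varepsilon/m$ fraction of the qubits, where $\varepsilon>0$ is a small constant.*

The fraction $\varepsilon/m$ is optimal up to a constant for schemes that use every edge in every round, since a $1/m$ fraction suffices to cut a bridge. The first bound is optimal as well.

**Theorem 1.2** (Lower bound, informal). *Consider the $n$-party star with erasure or depolarizing channels of any constant noise rate. For all large $n$ and $T$, some $T$-round quantum protocol needs $\Omega(T\log n)$ rounds to be simulated.*

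The hard protocol communicates only classical bits, but its inputs are quantum. Our proof gives no explicit bound on their size. Theorem 1.2 says nothing about protocols with classical inputs.

### B. Organization

The rest of this section explains the main ideas and the related work. Section II defines the model. Section III presents the coding scheme and Section IV analyzes it. Section V proves the lower bound. A subroutine for tracking the length of a transcript is deferred to the Appendix.

### C. Coding Scheme: Key Ideas

As in [BNTTU19], the parties first distribute entanglement and then teleport all their messages. Noise can no longer destroy quantum data. It can still mislead a party into applying a wrong unitary, which must later be inverted.

A first attempt is to let each pair of neighbors detect and invert such operations on their own. The difficulty is that an operation of $v$ can be inverted only after the neighbors of $v$ have inverted their later operations. An inverse applied too early is one more wrong operation. So whether $v$ succeeded depends on whether its neighbors succeeded, and so on through the network.

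We therefore separate two tasks. We define a *classical* protocol, the *ledger*, which receives the actions the parties really took and determines their true effect. It tells each party to advance, to undo, or to wait, and it sends four bits per link in each iteration. We then simulate the ledger over the noisy network, twice as fast as it grows. Most of the time a party is fully up to date and does the right thing. When it is not, the ledger records its action as junk and later has it removed.

To simulate the ledger we use the key idea of [GKR21]. Short hashes detect a disagreement on a link that was corrupted, but the resulting rewind spreads through the network by *direct requests*, one step at a time and without hashing. Hash collisions can then occur only on links that were themselves corrupted. They can be charged to the adversary even when the hashes have constant size.

The scheme of [GKR21] also stops the entire network whenever some party sees an error. Under random noise a large network always contains an error, so we replace this global flag by local ones.

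The lower bound comes from no-cloning. On a classical star, a leaf saves time by sending in advance its answers to all possible next messages [BEGH18]. In our protocol the possible answers are outcomes of incompatible measurements of one large register. With limited communication, a leaf can prepare essentially only one of them.

### D. Related work

Teleportation with active reversal, and the initial distribution of entanglement by a block code, are due to [BNTTU19]. Leung et al. [LNSTYY21] synchronize a classical description of a two-party quantum simulation by hashing. Work on quantum interconnects, such as [PBB+24], concerns entanglement distillation and does not code the accompanying classical interaction.

The potential in Section IV-D, and the tracing of delays along paths in space and time, follow [RS94]. Charging one-sided hash collisions to errors, and using small-bias seeds, follow [Hae14, GKR21, GKR22]. Our length tracking uses the trajectory codes of Ostrovsky, Rabani and Schulman [ORS09], for which we include a short construction. Explicit tree codes were announced recently [DO26, Wan26], but we do not need them.

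In the lower bound, the use of leaves that are silenced for $\Theta(\log n)$ rounds comes from [BEGH18]. The first-letter projections are a standard device for free groups; see, e.g., [Haa79].

## II. Preliminaries

*Notation.* Logarithms are to base 2. The network is a connected simple graph. A *link* $u\to v$ is an edge with a direction. We write $\mathcal N[v]$ for the set containing $v$ and its neighbors.

*Quantum protocols.* Each party has a workspace. Each edge has two qubits, one at each endpoint. In round $t=1,\dots,T$, each party $v$ applies a unitary $U_{v,t}$ to its workspace and the edge qubits it holds. Then the two qubits of every edge trade places. Measurements and randomness can be purified, so this form is general.

We let each qubit keep its name as it travels. The registers that $v$ holds in round $t$ then depend only on the parity of $t$. The protocol $\Pi$ implements $U_\Pi$, the product of all the gates in the order of their rounds.

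*Noise model.* In each round, every link carries one qubit. Some transmissions are *hit* and the others arrive intact. An adversary with a private quantum memory applies an arbitrary operation to its memory and the hit qubits. It may also read, free of charge, every bit that the scheme sends classically.

Under *random noise* of rate $p$, each transmission is hit independently with probability $p$. This includes the depolarizing and erasure channels. Under *adversarial noise* of rate $\mu$, the adversary chooses the hits adaptively, up to a $\mu$ fraction of all transmissions. Local operations and memories are noiseless.

*Coding schemes.* A scheme simulates $\Pi$ with error $\eta$ if, for every input, possibly entangled with a reference, the joint state of the output and the reference is within trace distance $\eta$ of the ideal one. There is no prior entanglement or shared randomness. A scheme is *efficient* if it runs in time $\mathrm{poly}(n,T,\log(1/\eta))$ with black-box access to the gates $U_{v,t}^{\pm1}$.

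*Codes and hash functions.* We use two known results.

**Fact 2.1** (e.g., [LZ23]). *There are constants $c_0,\gamma>0$ such that for every $k$ some code encodes $k$ qubits into at most $c_0k$ qubits and corrects any operation on at most $\gamma k$ of them. Encoding and decoding take polynomial time.*

**Fact 2.2** ([NN93, AGHP92]). *A seed of $O(\log(L/\beta))$ uniform bits can be expanded in polynomial time to a string $s\in\mathbb F_2^L$ such that $|\mathbb E(-1)^{\langle a,s\rangle}|\le\beta$ for every $a\neq0$.*

The $\kappa$-bit *hash* of a string consists of its inner products with $\kappa$ segments of a seed. For a uniform seed, two distinct strings of equal length collide with probability $2^{-\kappa}$.

A *walk* is a sequence $x_0=0,x_1,\dots,x_J$ in $\{0,\dots,J\}$ with $|x_j-x_{j-1}|\le1$. The following is proved in the Appendix.

**Lemma 2.3** (Length tracking). *There are labelings $\lambda_1,\dots,\lambda_J:\{0,\dots,J\}\to\{0,\dots,1199\}$ and a decoder, computable in time $\mathrm{poly}(J)$, with the following property. Suppose a sender follows a walk and transmits $\lambda_j(x_j)$ in step $j$. If the decoder's estimate of $x_j$ after step $j$ is wrong, then in some interval of steps ending at $j$ at least a quarter of the labels were corrupted.*

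## III. Coding Scheme for Quantum Networks

### A. Overview

The scheme has two parameters, a hash length $\kappa$ and a number of iterations $N\ge4T$ with $N\equiv T\pmod 2$. After a setup, each iteration has three phases.

1. **Synchronization.** The parties update their copies of the ledger.
2. **Action.** Each party stays idle or applies one unitary.
3. **Teleportation.** Each party teleports all the edge qubits it holds, by making Bell measurements. No corrections are applied.

The edge qubits trade places in every iteration, whatever the parties believe. Each teleportation multiplies a qubit by a uniformly random Pauli operator, given by the sender's outcome. The *frame* $K_{v,i}$ is the product of all these operators, over the iterations before $i$, on the qubits that $v$ holds in iteration $i$. Phases are ignored.

### B. The ledger

A non-idle *action* of $v$ is a triple $(t,\pm1,P)$, where $P$ is a Pauli operator on the edge qubits of $v$. It stands for the unitary $PU_{v,t}^{\pm1}P^\dagger$.

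The ledger maintains a set of *live pieces*, initially empty. A piece $(v,\sigma)$ represents the action of $v$ in iteration $\sigma$, and is either *good* or *junk*. Based on the pieces that are live at the start of iteration $i$, the ledger *prescribes* an action for $v$.

- **Undo.** Suppose $v$ has live junk, and its latest junk piece $(v,\sigma)$ has action $W$. If $\sigma\equiv i\pmod2$ and no party in $\mathcal N[v]$ has a live piece later than $\sigma$, prescribe $K_{v,i}K_{v,\sigma}^\dagger W^\dagger K_{v,\sigma}K_{v,i}^\dagger$.
- **Gate.** Suppose $v$ has exactly $t-1<T$ good pieces. If $t\equiv i\pmod 2$, and every party in $\mathcal N[v]$ has no live junk and at least $t-1$ good pieces, prescribe $K_{v,i}U_{v,t}K_{v,i}^\dagger$.
- **Idle.** In all other cases, prescribe nothing.

Every prescription is again a triple of the above form.

The action that $v$ really takes receives a *verdict*. The verdict is `idle` if $v$ stays idle. It is `undo` or `gate` if $v$ takes the prescribed action of that kind. Otherwise it is `junk`. The verdicts `gate` and `junk` create a good piece and a junk piece, respectively. The verdict `undo` deletes the latest junk piece of $v$. Good pieces are never deleted.

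The *report* of $u$ to $v$ for iteration $i$ consists of the verdict of $u$ and its Bell outcome on the link $u\to v$. The $i$-th *record* of $v$ is the tuple of reports to $v$ for iteration $i$. The next observation is immediate from the definitions.

**Observation 3.1.** *From its own actions and outcomes and its first $i-1$ records, $v$ can compute its prescription for iteration $i$. Once that iteration is over, it can also compute its reports for iteration $i$.*

### C. The coding scheme

Party $v$ keeps a stack of $\ell_v$ records, which may be wrong. It runs the computation of Observation 3.1 on this stack, ignoring any `undo` that has nothing to delete. For each link $u\to v$, during the synchronization phase of iteration $i$, we use two lists:

- $\mathrm{Out}_{u\to v}$ is the list of the first $\min(\ell_u+1,\,i-1)$ reports of $u$ to $v$, as computed from the stack of $u$.
- $\mathrm{In}_{u\to v}$ is the list of the $\ell_v$ reports of $u$ stored in the stack of $v$.

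**Algorithm 1: A noise-resilient simulation of $\Pi$.**

*Setup.* For each link, the sender prepares $\Theta(\kappa N)$ EPR pairs, at least $\kappa N$ of them, and sends the receiver's halves using Fact 2.1. Of these pairs, $N$ are kept for teleportation. The rest are measured. The resulting shared bits are expanded by Fact 2.2, with $\beta=2^{-5\kappa N}$, into $2N$ hash seeds, one for each step below. Lists are padded to $4N$ bits before hashing.

*Iteration $i=1,\dots,N$.*

1. Perform the following *step* twice, in parallel on all links $u\to v$.
   - Party $v$ sends the label of $\ell_v$ from Lemma 2.3, with $J=2N$. Party $u$ decodes an estimate $\hat\ell$.
   - If $\hat\ell>|\mathrm{Out}_{u\to v}|$, then $u$ replies `rewind`. Otherwise it replies with the hash of the first $\hat\ell$ entries of $\mathrm{Out}_{u\to v}$, followed by entry $\hat\ell+1$, or by `wait` if there is no such entry.
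   - If some reply is `rewind`, or contains a hash different from that of $\mathrm{In}_{u\to v}$, then $v$ pops its top record, if it has one. Otherwise, if no reply contains `wait` and $\ell_v<i-1$, it pushes the received entries as a new record.
2. If $\ell_v=i-1$, then $v$ takes the action prescribed according to its stack. Otherwise it stays idle.
3. Each party teleports all its edge qubits.

*Finalization.* For each edge qubit, each endpoint sends the product of its own Bell outcomes on that qubit, repeated $\kappa N$ times. The parties decode by majority and remove the frames.

Every label and every reply is sent as a *packet* of $\Theta(\kappa)$ bits, at least $\kappa$, in a binary code of relative distance $1/4$. A packet is *corrupted* if it is decoded incorrectly. The scheme takes $O(\kappa N)$ rounds. For $\kappa=O(\log(\Delta+1))$ the packet code can be found and decoded by brute force, and the scheme is efficient.

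## IV. Coding Scheme for Quantum Networks: Analysis

This section proves the following theorem.

**Theorem 4.1.** *There are constants $p_0,\varepsilon>0$ such that, for every network, every $T$-round protocol $\Pi$ and every $\eta\in(0,1)$, Algorithm 1 with suitable parameters efficiently simulates $\Pi$ with error $\eta$*

1. *in $O(T\log(\Delta+1)+\log(n/\eta))$ rounds, under random noise of rate $p\le p_0$;*
2. *in $O(T+\log(n/\eta))$ rounds, under adversarial noise of rate $\varepsilon/m$.*

Section IV-A reduces correctness to a classical event. Section IV-B defines *trails*, along which we charge delays. Section IV-C shows that the simulation fails only if some trail meets many parties with an outdated ledger. Section IV-D traces these events back to corrupted packets and hash collisions. Section IV-E bounds the collisions, and Section IV-F completes the proof.

Until Section IV-F we assume that every setup block has few enough hits to be corrected. The decoded EPR pairs are then exact, and hence independent of the adversary.

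### A. The joint state

Call a party *settled* if it has $T$ good pieces and no live junk.

**Lemma 4.2.** *If all parties are settled after iteration $N$ and the finalization messages are decoded correctly, then the scheme applies exactly $U_\Pi$.*

*Proof.* Define the *effect* of an action $W$ of $v$ in iteration $i$ to be $K_{v,i}^\dagger WK_{v,i}$. We claim that, up to the current frames, the state always equals the input acted on by the effects of the live pieces, in chronological order. Pieces of the same iteration act on disjoint registers, so their order is immaterial.

Teleportation changes only the frames. The verdicts `idle`, `gate` and `junk` preserve the claim by definition. Now suppose $v$ undoes $(v,\sigma)$ in iteration $i$. Since $\sigma\equiv i$, it holds the same registers as in iteration $\sigma$, and its effect is the inverse of the effect of $(v,\sigma)$. The live pieces in between belong to parties outside $\mathcal N[v]$. Pieces of other parties from iterations $\sigma$ and $i$ also act on other registers. So the two effects cancel, which proves the claim.

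At the end only good pieces are live, and their effects are the gates $U_{v,t}$, each on the correct registers. The Gate rule places $U_{v,t}$ after $U_{u,t-1}$ for every $u\in\mathcal N[v]$. Hence gates that share a register appear in the order of their rounds, and the product is $U_\Pi$. Since $N\equiv T$, every qubit ends at the correct party. ∎

Bell outcomes are uniform whatever state is teleported. Thus the classical history of the execution is independent of the input, and the error is at most the probability that the setup or the hypothesis of Lemma 4.2 fails.

### B. Trails and bad points

A *point* is a pair $(v,i)$ of a party and an iteration. A *trail* is a nonempty sequence of points with consecutive iterations, in which successive parties are at distance at most 2. Its *span* is its set of iterations. Each party has at most $B=\Delta^2+1$ parties within distance 2.

Let $F,F'$ be sets of points. We say that $F'$ is *$\delta$-explained* by $F$ if for every $(v,i)\in F'$ there is a trail that ends at party $v$, has $i$ in its span, and has at least a $\delta$ fraction of its points in $F$.

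Let $\mathrm{times}(F)$ be the number of iterations in which $F$ has a point. A random set $F$ is *$q$-sparse* if $\Pr[S\subseteq F]\le q^{|S|}$ for every fixed set $S$ of points with distinct iterations.

**Lemma 4.3.** *Suppose $F'$ is always $\delta$-explained by $F$. Then $\mathrm{times}(F')\le(2/\delta)\,\mathrm{times}(F)$. If $F$ is $q$-sparse, then $F'$ is $(64Bq^\delta)^{1/2}$-sparse.*

*Proof.* Let $S\subseteq F'$ have distinct iterations, and choose a trail for each of its points. Take a minimal subfamily whose spans cover the iterations of $S$, and sort it by starting time. The odd-numbered spans are pairwise disjoint, and so are the even-numbered ones. One of these two classes has total length $k\ge|S|/2$. It contains at least $\delta k$ points of $F$ with distinct iterations. This gives the first claim.

For the second claim, fix $S$ and $k$. The class and its points in $F$ are specified by:

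- the points of $S$ whose trails are used, with at most $2^{|S|}\le4^k$ choices;
- the lengths of the trails, with at most $2^k$ choices;
- the position of each of these points within its span, with at most $2^k$ choices;
- the parties along the trails, with at most $B^k$ choices;
- the subset of points in $F$, with at most $2^k$ choices.

Hence $\Pr[S\subseteq F']\le\sum_{k\ge|S|/2}(32Bq^\delta)^k$. If $64Bq^\delta\le1$, this is at most $(64Bq^\delta)^{|S|/2}$. Otherwise the claim is trivial. ∎

Let $c_v\le\ell_v$ be the length of the longest prefix of the stack of $v$ that consists of true records.

**Definition 4.4.** A point $(v,i)$ is *bad* if $c_v<i-1$ at the end of the synchronization phase of some iteration $i'\ge i$.

At a point that is not bad, the party takes its prescribed action. In particular, junk is created only at bad points.

### C. Bounding the delay caused by bad points

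Let $M(v,\tau)$ be the largest number of bad points on a trail with span $\{1,\dots,\tau\}$ that ends at $v$, and let $M(v,0)=0$. The main lemma of this subsection is the following.

**Lemma 4.5.** *If $v$ is not settled after iteration $\tau$, then $\tau\le2T+4M(v,\tau)$.*

We first bound the lifetime of junk, and then the progress of the good pieces.

**Claim 4.6.** *If a junk piece $(v,\sigma)$ is live after iteration $\tau\ge\sigma$, then some trail from $(v,\sigma)$ to $(v,\tau)$ has at least $(\tau-\sigma+3)/4$ bad points.*

*Proof.* We use induction on $\tau-\sigma$. The point $(v,\sigma)$ is bad, which suffices when $\tau-\sigma\le1$. Otherwise, choose $\tau'\in\{\tau-1,\tau\}$ with $\tau'\equiv\sigma$. Then $\tau'\ge\sigma+2$, and the piece was not undone in iteration $\tau'$.

If $(v,\tau')$ is bad, take the trail given by induction for $\tau'-1$ and extend it at $v$. This adds a bad point and at most two iterations.

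If $(v,\tau')$ is not bad, then undoing the piece was not prescribed. So some piece $(u,\sigma')$ with $u\in\mathcal N[v]$ and $\sigma<\sigma'<\tau'$ was live after iteration $\tau'-1$. It was created while $(v,\sigma)$ was live, so it is junk. Follow the trail given by induction from $(v,\sigma)$ to $(v,\sigma'-1)$, then the one from $(u,\sigma')$ to $(u,\tau'-1)$, and then return to $v$. Four times the number of bad points is at least
$$(\sigma'-1-\sigma+3)+(\tau'-1-\sigma'+3)\ \ge\ \tau-\sigma+3.\qquad∎$$

Let $g(v,\tau)$ be the number of good pieces of $v$ after iteration $\tau$.

**Claim 4.7.** *If $g(v,\tau)<T$, then $\tau\le2g(v,\tau)+4M(v,\tau)+1$.*

*Proof.* We use induction on $\tau$, the case $\tau\le1$ being trivial. Let $t=g(v,\tau)+1$, and choose $\tau'\in\{\tau-1,\tau\}$ with $\tau'\equiv t$.

*Case 1: Some $u\in\mathcal N[v]$ has $g(u,\tau'-1)\le t-2$.* By induction, $\tau'-1\le2(t-2)+4M(u,\tau'-1)+1$. The claim follows from $\tau\le\tau'+1$ and $M(u,\tau'-1)\le M(v,\tau)$.

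*Case 2: Some junk piece $(u,\sigma)$ with $u\in\mathcal N[v]$ is live after iteration $\tau'-1$.* By Claim 4.6,
$$4M(v,\tau)\ge4M(v,\sigma-1)+\tau'-\sigma+2.$$
By induction, $4M(v,\sigma-1)\ge\sigma-2-2(t-1)$. Together these give $4M(v,\tau)\ge\tau-1-2(t-1)$.

*Case 3: Neither holds.* Then gate $t$ was prescribed for $v$ in iteration $\tau'$ and was not performed. So $(v,\tau')$ is bad, and $M(v,\tau)\ge M(v,\tau'-1)+1$. The claim follows by induction for $\tau'-1\ge\tau-2$. ∎

It remains to show that a party that has finished does not keep spoiling its output.

*Proof of Lemma 4.5.* Suppose $v$ is settled after iteration $j$ and $(v,j+1)$ is not bad. We claim that $v$ never acts again. In every later iteration its first $j$ records are true, so it computes its first $j$ verdicts correctly. By induction it has been idle since, so its later verdicts are `idle` whatever the rest of its stack contains. It therefore finds itself settled and stays idle.

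We now use induction on $\tau$. The case $\tau=0$ is trivial, and Claim 4.7 handles $g(v,\tau)<T$. Otherwise some junk piece $(v,\sigma)$ is live after iteration $\tau$. Let $s\ge0$ be the last index before $\sigma$ after which $v$ was not settled. Since $v$ acts in iteration $\sigma$, the previous paragraph shows that $(v,s+2),\dots,(v,\sigma-1)$ are all bad. By Claim 4.6 and induction,
$$4M(v,\tau)\ \ge\ 4M(v,s)+(\sigma-s-2)+(\tau-\sigma+3)\ \ge\ \tau-2T.\qquad∎$$

### D. The potential function

A step is *dangerous* for $u\to v$ if $\ell_v\le|\mathrm{Out}_{u\to v}|$ and $\mathrm{In}_{u\to v}$ is not a prefix of $\mathrm{Out}_{u\to v}$. A *collision* occurs if, in a dangerous step, $\mathrm{In}_{u\to v}$ and the first $\ell_v$ entries of $\mathrm{Out}_{u\to v}$ have the same hash. The step is *faulty* for $u\to v$ if there is a collision, the reply is corrupted, or $\hat\ell\neq\ell_v$.

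We measure the progress of $v$ by the potential
$$\phi_v=2c_v-\ell_v.$$
In iteration $i$ we have $\phi_v\le c_v\le\ell_v\le i-1$. Primes denote values after a step.

**Lemma 4.8.** *In every step, $\phi_v'\ge\phi_v-1$. If a step of iteration $i$ is not faulty for any link into $v$, then*
$$\phi_v'\ \ge\ \min\Big(i-1,\ 1+\min_{u\in\mathcal N[v]}\phi_u\Big).$$

*Proof.* The first claim is clear. For the second, recall from Observation 3.1 that if entry $r$ of $\mathrm{Out}_{u\to v}$ is wrong, then $c_u\le r-2$.

*Case 1: $v$ pops a record.* If $c_v<\ell_v$, then $\phi_v'=\phi_v+1$. If $c_v=\ell_v$, then for some neighbor $u$, either $\ell_v>|\mathrm{Out}_{u\to v}|$ or one of the first $\ell_v$ entries of $\mathrm{Out}_{u\to v}$ is wrong. In both cases $c_u\le\ell_v-2$. Thus $\phi_v'=\ell_v-1\ge\phi_u+1$.

*Case 2: $v$ does not pop, and its new stack contains a wrong record.* Then $c_v'=c_v$, and each new list $\mathrm{In}_{u\to v}$ is a prefix of the old $\mathrm{Out}_{u\to v}$. For some $u$, entry $c_v+1$ is wrong, so $c_u\le c_v-1$. Also $\ell_v'\le\ell_u+1$. Hence
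$$\phi_v'\ge2(c_u+1)-(\ell_u+1)=\phi_u+1.$$

*Case 3: $v$ does not pop, and its new stack is entirely true.* If it pushes, then $\phi_v'=\phi_v+1$. If not, then either $\phi_v'=\ell_v=i-1$, or some neighbor replied `wait` because $\ell_v=\ell_u+1$. In the latter case $\phi_v'\ge\phi_u+1$. ∎

Define three sets of points.

- $(v,i)\in F_0$ if, in iteration $i$, a packet is corrupted or a collision occurs on an edge with an endpoint in $\mathcal N[v]$.
- $(v,i)\in F_1$ if a step of iteration $i$ is faulty for some link into a party of $\mathcal N[v]$.
- $F_2$ is the set of bad points.

**Lemma 4.9.** *$F_1$ is $\frac18$-explained by $F_0$, and $F_2$ is $\frac14$-explained by $F_1$.*

*Proof.* Let $(v,i)\in F_1$. If the fault is a collision or a corrupted reply, then $(v,i)\in F_0$. If it is a wrong estimate, Lemma 2.3 gives an interval of $s$ steps, ending in iteration $i$, with at least $s/4$ corrupted labels on that edge. This interval meets at most $s$ iterations, and at least $s/8$ of them contain a corrupted label. The trail that stays at $v$ proves the first claim.

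For the second claim, let $D(v,i)=i-1-\phi_v\ge0$, measured after the synchronization phase of iteration $i$. Then $D(v,1)=0$, and $D(v,i)\le D(v,i-1)+3$ always holds. If $(v,i)\notin F_1$ and $D(v,i)>0$, two applications of Lemma 4.8 give a party $u$ within distance 2 of $v$ with
$$D(u,i-1)\ge D(v,i)+1.$$

Let $(v,i)$ be bad, as witnessed by iteration $i'$. Then $D(v,i')\ge i'-i+1$. Trace a trail backwards from $(v,i')$. At a point of $F_1$ stay at the same party, and at any other point move to the party $u$ above. Stop just before reaching a point with $D=0$.

If the trail has $k$ points and $f$ of them are in $F_1$, then $D(v,i')\le3f-(k-f)$. So $4f\ge k+(i'-i+1)$. Extend the trail backwards to iteration $i$ if necessary. Its length is then at most $4f$. ∎

### E. Bounding hash collisions

Against an adversary we want $\kappa=O(1)$. A hash then fails with constant probability, so we must show that dangerous steps are rare. This is where the direct rewinds matter: a rewind that merely passes through a link never makes it dangerous.

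**Lemma 4.10.** *On every link, the number of dangerous steps is at most four times the number of steps that are faulty for that link.*

*Proof.* Fix $u\to v$ and omit the subscripts. Let $d$ be $|\mathrm{In}|$ minus the length of the longest common prefix of In and Out. Say that the link *overhangs* if $|\mathrm{In}|>|\mathrm{Out}|$. Put $\psi=d-1$ if it overhangs and $\psi=d$ otherwise. Then $\psi\ge0$, and initially $\psi=0$.

In one step, each list gains a last entry, loses its last entry, or stays the same. So $\psi$ grows by at most 3. Between iterations Out may gain an entry, but only if it was at least as long as In, and then $\psi$ is unchanged.

Consider a step that is not faulty for this link.

- If it is dangerous, then $v$ pops. The common prefix is shorter than both lists, so it survives. Thus $\psi'\le d'=d-1=\psi-1$.
- If the link overhangs, then $u$ replies `rewind` and $v$ pops. If Out does not shrink, then $\psi'\le d'\le d-1=\psi$. If Out shrinks, the link still overhangs and $d'\le d$, so again $\psi'\le\psi$.
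- Otherwise $d=0$, and the new In is a prefix of the old Out. So it is a prefix of the new Out, or extends it by one entry. Either way $\psi'=0$.

Hence the number of dangerous steps that are not faulty is at most three times the number of faulty steps. ∎

**Lemma 4.11.** *Suppose the hash seeds are uniform, $\kappa=22$, and at most $h$ packets are corrupted, where $h\ge1$ is an integer. Then the total number $X$ of collisions satisfies $\Pr[X\ge h]\le2^{1-2h}$.*

*Proof.* On each link, cover the steps with a wrong estimate by disjoint intervals from Lemma 2.3, working from right to left. This shows that there are at most four such steps per corrupted label. Summed over all links, there are therefore at most $4h+X$ faulty steps, and at most $16h+4X$ dangerous steps. If $X\ge h$, the latter number is at most $20X$.

List the dangerous steps of all links chronologically, breaking ties in a fixed order. The two strings compared in a step are fixed before its seed is used. So each dangerous step is a collision with probability $2^{-22}$, given the earlier ones. If $X=k\ge h$, then $k$ of the first $20k$ are collisions. The probability of this for some $k\ge h$ is at most
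$$\sum_{k\ge h}2^{20k}2^{-22k}\le2^{1-2h}.\qquad∎$$

Finally, the expanded seeds are as good as uniform ones.

**Lemma 4.12.** *Replacing all expanded seeds by uniform strings changes the probability that all parties end up settled by at most $2m\,2^{-\kappa N}$.*

*Proof.* Replace the strings one link at a time. The entire execution, including the adversary, accesses the string of a link only through the hashes computed by its endpoints. These amount to at most $4\kappa N$ adaptive linear queries.

By Fourier expansion, a fixed system of affine equations holds with probabilities that differ by at most $\beta$ under the two distributions. For each fixed sequence of answers, average this bound over the queries that the execution makes when given those answers. Summing over the sequences of answers bounds the change by $2^{4\kappa N}\beta=2^{-\kappa N}$. ∎

### F. Completing the proof of Theorem 4.1

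By Lemma 4.12 we may assume uniform seeds. Since $N\ge4T$, Lemma 4.5 shows that all parties are settled at the end unless the following event occurs:

$(\ast)$ Some trail with span $\{1,\dots,N\}$ has at least $N/8$ bad points.

*Random noise.* Let $\kappa=C\lceil\log(\Delta+1)\rceil$ for a large constant $C$. Choose $p_0$ so small that each packet is corrupted with probability at most $2^{-\kappa}$, and each setup or finalization message fails with probability $2^{-\Omega(\kappa N)}$. This choice does not depend on $\kappa$ or $N$.

In one iteration, an edge carries eight packets and four hash comparisons. Conditioning on the earlier iterations shows that $F_0$ is $q_0$-sparse, with $q_0=12\Delta(\Delta+1)2^{-\kappa}$. By Lemmas 4.9 and 4.3, $F_2$ is $q_2$-sparse, with $q_2=(\Delta+1)^{O(1)}2^{-\kappa/128}$. A union bound over trails and their subsets gives, for large $C$,
$$\Pr[(\ast)]\le n(2B)^Nq_2^{N/8}\le n\,2^{-\Omega(\kappa N)}.$$
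The total error is $O(m)2^{-\Omega(\kappa N)}$. Taking $N=4T+O(1+\log(n/\eta)/\kappa)$ proves the first part.

*Adversarial noise.* Let $\kappa=22$, $N\ge8192$ and $h=\lfloor N/4096\rfloor$. The scheme makes $O(mN)$ transmissions, so the adversary has $O(\varepsilon N)$ hits. For small $\varepsilon$, it cannot spoil any setup or finalization message, and it corrupts at most $h$ packets.

By Lemma 4.11, except with probability $2^{1-2h}$ we have $\mathrm{times}(F_0)\le2h$. Lemmas 4.9 and 4.3 then give
$$\mathrm{times}(F_2)\le8\cdot16\cdot2h\le N/16,$$
which rules out $(\ast)$. The total error is $O(m)2^{-\Omega(N)}$. Taking $N=4T+O(\log(2n/\eta))$ proves the second part. ∎

## V. A Matching Lower Bound for the Star

Consider a star with a hub and $\Delta$ leaves. Each qubit sent from a leaf to the hub is erased independently with probability $p$, and the hub sees the erasures. The other direction is noiseless. The parties can add noise themselves, so a lower bound here also applies to erasure or depolarizing noise in both directions.

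**Theorem 5.1.** *Fix $p\in(0,1)$, let $\Delta$ be sufficiently large, and put $L=\lfloor\log\Delta/(2\log(1/p))\rfloor$. For every $T\ge212$ there is a $2T$-round protocol on the star that cannot be simulated with error $1/2$ in $R=\lfloor LT/204\rfloor$ rounds.*

Section V-A defines a sequence of protocols $\Pi_k$ with growing inputs. We assume that each of them has an $R$-round simulation. Section V-B passes to a limit of these simulations, Section V-C bounds its progress, and Section V-D derives a contradiction.

### A. The protocol

For $t=1,\dots,T$, let $\Gamma_t$ be the free product of $2^{t-1}$ groups of order two, with generators $z_h$ for $h\in\{0,1\}^{t-1}$. Let $\Gamma=\Gamma_1\times\dots\times\Gamma_T$. This group is residually finite. So it has finite quotients $\Gamma^{(k)}$ such that every $g\ne1$ has a nontrivial image for all large $k$.

In $\Pi_k$, the input of each leaf is a register with basis $\Gamma^{(k)}$. Left multiplication by $z_h$ is a real symmetric involution on this register, and hence a binary observable. For $t=1,\dots,T$, every leaf measures $z_{b_1\cdots b_{t-1}}$ and sends its outcome to the hub. The hub then broadcasts the parity $b_t$ of the outcomes. Finally the hub outputs $b=b_1\cdots b_T$.

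Let the input of each leaf $i$ be maximally entangled with a reference register. Let $Z_{i,h}$ denote the action of $z_h$ on that reference. For $|h|\le T$, define
$$Q_h=\prod_{s=1}^{|h|}\frac12\Big(1+(-1)^{h_s}\prod_iZ_{i,h_{<s}}\Big),$$
where $h_{<s}=h_1\cdots h_{s-1}$. The factors commute. For each $t$, the operators $Q_h$ with $|h|=t$ form a projective measurement.

Consider the test that reads the hub's output $b$ and accepts according to $Q_b$. In the ideal execution, measuring $z_h$ on an input and on its reference gives the same outcome. So the test accepts with probability 1. A simulation with error $1/2$ therefore passes it with probability at least $1/2$.

### B. Passing to the limit

Purify each simulation, and treat every transmitted qubit as a separate wire. A wire is written by its sender in one round and, unless it is erased, read by its receiver in the next. After round $R$, the hub applies a last unitary and measures its output.

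Let $H_i$ consist of the reference, input and ancillas of leaf $i$, with initial vector $\xi_i$. The group $\Gamma$ acts on $H_i$ through the reference, and this action commutes with all unitaries of the simulation.

**Lemma 5.2.** *There is an $R$-round execution of this form, passing the test with probability at least $1/2$, in which $H_i=\ell^2(\Gamma)\otimes H_i'$ for every leaf. The group acts by left multiplication on the first factor and commutes with all the unitaries, and $\xi_i=\delta_1\otimes\xi_i'$.*

*Proof.* Write each unitary as a matrix indexed by the wires it touches. Its entries are contractions on one party's space, and its size is independent of $k$. There are finitely many erasure patterns. Hence the acceptance probability is a fixed polynomial in inner products $\langle\xi,A\xi\rangle$. Here $\xi$ is one party's initial vector, and $A$ is a word in that party's matrix entries, their adjoints, group elements and output projections.

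Take the ultraproduct of each party's spaces, vectors and operators along a free ultrafilter on $k$. Unitarity and commutation are preserved, and the inner products converge. So the acceptance probability remains at least $1/2$.

Let $\pi$ be the resulting representation of $\Gamma$ on $H_i$. By the choice of the quotients, $\langle\xi_i,\pi(g)\xi_i\rangle=0$ for $g\ne1$. Thus $\xi_i$ generates a copy of the left regular representation. Extend this copy to a maximal orthogonal family of closed invariant subspaces, each equivalent to a subrepresentation of the regular representation. Let $H$ be their direct sum.

Every operator $A$ commuting with $\pi(\Gamma)$ preserves $H$. Otherwise, $A$ followed by the projection onto $H^\perp$ would be a nonzero intertwiner on some member of the family. Its polar decomposition would yield a further member inside $H^\perp$, contradicting maximality.

So the unitaries of leaf $i$ can be restricted to $H$. Embed $H$ equivariantly in $\ell^2(\Gamma)\otimes H_i'$, sending $\xi_i$ to $\delta_1\otimes\xi_i'$. Extend the unitaries by the identity on the orthogonal complement. ∎

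### C. Bounding the progress of a simulation

We work in the execution of Lemma 5.2. For $|h|=t-1$, let $P_{i,h}$ project $H_i$ onto the group elements whose $\Gamma_t$-coordinate, as a reduced word, begins with $z_h$. These projections have three properties.

- **(P1)** For fixed $i$ and $|h|$, they are mutually orthogonal and annihilate $\xi_i$.
- **(P2)** $P_{i,h}$ commutes with $Z_{j,h'}$ and $P_{j,h'}$ whenever $j\ne i$ or $|h'|\ne|h|$. It also commutes with the unitaries of all parties other than leaf $i$.
- **(P3)** $(1-P_{i,h})Z_{i,h}(1-P_{i,h})=0$, since multiplying by $z_h$ a word that does not begin with $z_h$ gives one that does.

Define $G_{i,0}=1$ and, for $1\le t\le T$, the projection
$$G_{i,t}=\sum_{|h|=t-1}P_{i,h}Q_h.$$
Informally, $G_{i,t}$ is the event that leaf $i$ has prepared its $t$-th answer for the true history. The next lemma says that the history cannot be predicted far beyond the last such answer.

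**Lemma 5.3.** *Fix a leaf $i$ and $0\le t\le T$. Let $E_h$, for $|h|=t$, be mutually orthogonal projections that commute with $Z_{j,h'}$ and $P_{i,h'}$ for all $j$ and all $|h'|<t$. Then for every vector $\Psi$,*
$$\Big\|\sum_{|h|=t}E_hQ_h\Psi\Big\|\le\sum_{s=0}^t2^{-(t-s)/2}\,\|G_{i,s}\Psi\|.$$

*Proof.* Fix $h$. Let $q_s$ be the $s$-th factor of $Q_h$, let $p_s=P_{i,h_{<s}}$, and put $\bar p_s=1-p_s$. Operators with different indices $s$ commute. By (P3), $\bar p_sq_s\bar p_s=\bar p_s/2$, so $\|q_s\bar p_s\|\le2^{-1/2}$.

Put $p_0=1$ and decompose the identity as
$$1=\sum_{s=0}^tp_s\bar p_{s+1}\cdots\bar p_t.$$
In the term with index $s$, each later index contributes a factor $2^{-1/2}$ to the norm. Dropping the contraction $q_s$, we get
$$\|Q_hE_h\Psi\|\le2^{-t/2}\|E_h\Psi\|+\sum_{s=1}^t2^{-(t-s)/2}\,\|E_hP_{i,h_{<s}}Q_{h_{<s}}\Psi\|.$$

The left side of the lemma is the $\ell^2$-norm, over $h$, of the numbers $\|Q_hE_h\Psi\|$. Since the $E_h$ are orthogonal, we have $\sum_h\|E_h\Psi\|^2\le\|\Psi\|^2$ and
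$$\sum_h\|E_hP_{i,h_{<s}}Q_{h_{<s}}\Psi\|^2\le\sum_{|h'|=s-1}\|P_{i,h'}Q_{h'}\Psi\|^2=\|G_{i,s}\Psi\|^2.$$
The triangle inequality in $\ell^2$ completes the proof. ∎

Fix an erasure pattern, and let $\Psi_r$ be the state after round $r$. Define the potential
$$\Phi(r)=\max_i\sum_{t=0}^T2^{t/4}\,\|G_{i,t}\Psi_r\|.$$
Then $\Phi(r)\ge1$ always, and $\Phi(0)=1$ by (P1).

**Lemma 5.4.** *Let $r<r'$. If two leaves have all their transmissions erased in rounds $r+1,\dots,r'-1$, then $\Phi(r')\le9\Phi(r)$. In particular, $\Phi(r+1)\le9\Phi(r)$ always holds.*

*Proof.* Fix a leaf $j$, and let $i\neq j$ be one of the two erased leaves. No wire written by $i$ in rounds $r+1,\dots,r'$ is read by round $r'$. So its unitaries in these rounds can be postponed. That is, $\Psi_{r'}=V\Psi$, where $V$ is their product and $\Psi$ is obtained from $\Psi_r$ by unitaries of the other parties.

All unitaries commute with the operators $Z$. Together with (P2), this gives
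$$\|G_{j,t+1}\Psi_{r'}\|=\|G_{j,t+1}\Psi\|\qquad\text{and}\qquad\|G_{i,s}\Psi\|=\|G_{i,s}\Psi_r\|.$$
Lemma 5.3 with $E_h=P_{j,h}$ now yields, for $0\le t<T$,
$$\|G_{j,t+1}\Psi_{r'}\|\le\sum_{s=0}^t2^{-(t-s)/2}\,\|G_{i,s}\Psi_r\|.$$
Multiplying by $2^{(t+1)/4}$ and summing over $t$, we obtain
$$\Phi(r')\le1+\frac{2^{1/4}}{1-2^{-1/4}}\,\Phi(r)\le9\Phi(r).\qquad∎$$

### D. Completing the proof of Theorem 5.1

Pad the execution to $W=\lceil R/L\rceil$ windows of $L$ rounds each. The hub's last unitary commutes with every $G_{i,s}$. Apply Lemma 5.3 with $t=T$ and with the hub's output projections as the $E_h$. For a fixed erasure pattern, it shows that the test accepts with probability at most $2^{-T/2}\Phi(WL)^2$.

Call a window *blocked* if two leaves have all their transmissions in it erased. A given leaf is erased throughout a window with probability $p^L\ge\Delta^{-1/2}$. Splitting the leaves into two halves shows that, for large $\Delta$, a window fails to be blocked with probability at most
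$$2\exp\big(-\lfloor\Delta/2\rfloor/\sqrt\Delta\big)\le1/L.$$

Let $Y$ count each blocked window once and each other window $L$ times. By Lemma 5.4, $\Phi(WL)\le9^Y$. Also $\mathbb EY\le2W$, so $\Pr[Y>8W]\le1/4$. The test therefore accepts with probability at most
$$\tfrac14+2^{-T/2}\,9^{16W}.$$

For $T\ge212$ we have $W<T/204+1\le(T-4)/102$. Since $16\log9<51$, the acceptance probability is less than $1/2$. This contradicts Lemma 5.2. Hence some $\Pi_k$ has no $R$-round simulation with error $1/2$. ∎

## References

[AGHP92] N. Alon, O. Goldreich, J. Håstad, and R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures & Algorithms*, 1992.

[BEGH18] M. Braverman, K. Efremenko, R. Gelles, and B. Haeupler. Constant-rate coding for multiparty interactive communication is impossible. *J. ACM*, 2018.

[BNTTU19] G. Brassard, A. Nayak, A. Tapp, D. Touchette, and F. Unger. Noisy interactive quantum communication. *SIAM J. Comput.*, 2019. arXiv:1309.2643.

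[DO26] S. Dittmer and R. Ostrovsky. Explicit O(1) tree code. arXiv:2611.35200, 2026.

[GKR21] R. Gelles, Y. T. Kalai, and G. Ramnarayan. Efficient multiparty interactive coding, Part I: Oblivious insertions, deletions and substitutions. *IEEE Trans. Inf. Theory*, 2021. arXiv:1901.09863.

[GKR22] R. Gelles, Y. T. Kalai, and G. Ramnarayan. Efficient multiparty interactive coding, Part II: Non-oblivious noise. *IEEE Trans. Inf. Theory*, 2022.

[Haa79] U. Haagerup. An example of a non nuclear C\*-algebra, which has the metric approximation property. *Invent. Math.*, 1979.

[Hae14] B. Haeupler. Interactive channel capacity revisited. *FOCS*, 2014.

[HS16] W. M. Hoza and L. J. Schulman. The adversarial noise threshold for distributed protocols. *SODA*, 2016.

[JKL15] A. Jain, Y. T. Kalai, and A. Lewko. Interactive coding for multiparty protocols. *ITCS*, 2015.

[LNSTYY21] D. Leung, A. Nayak, A. Shayeghi, D. Touchette, P. Yao, and N. Yu. Capacity approaching coding for low noise interactive quantum communication, Part I: Large alphabets. *IEEE Trans. Inf. Theory*, 2021. arXiv:2001.02818.

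[LZ23] A. Leverrier and G. Zémor. Decoding quantum Tanner codes. *IEEE Trans. Inf. Theory*, 2023.

[NN93] J. Naor and M. Naor. Small-bias probability spaces: Efficient constructions and applications. *SIAM J. Comput.*, 1993.

[ORS09] R. Ostrovsky, Y. Rabani, and L. J. Schulman. Error-correcting codes for automatic control. *IEEE Trans. Inf. Theory*, 2009.

[PBB+24] C. A. Pattison, G. Baranes, J. P. Bonilla Ataides, M. D. Lukin, and H. Zhou. Fast quantum interconnects via constant-rate entanglement distillation. arXiv:2408.15936, 2024.

[RS94] S. Rajagopalan and L. J. Schulman. A coding theorem for distributed computation. *STOC*, 1994.

[Sch96] L. J. Schulman. Coding for interactive communication. *IEEE Trans. Inf. Theory*, 1996.

[Wan26] H. Wang. Explicit asymptotically good linear tree codes with efficient decoding. arXiv:2612.00857, 2026.

## Appendix: The Length-Tracking Mechanism

We prove Lemma 2.3. Efficient codes of this kind are due to [ORS09]. The construction below uses the method of conditional expectations.

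### A. The labels

Let $P$ be the least prime larger than $\max(J,1200)$. For $\alpha_j\in\mathbb Z_P$, put
$$\lambda_j(x)=\big\lfloor1200\,(\alpha_jx\bmod P)/P\big\rfloor.$$
Call an integer $d$ *close at step $j$* if $\alpha_jd$ is congruent modulo $P$ to an integer of absolute value less than $P/1200$. If $\lambda_j(x)=\lambda_j(x')$, then $x-x'$ is close at step $j$. For $0<|d|\le J$ and uniform $\alpha_j$, the probability that $d$ is close is at most $2/1200+1/P\le1/400$.

A *divergence* ending at $j$ is a sequence $d_a,\dots,d_j$ of nonzero integers in $[-J,J]$, where $1\le a\le j$, $|d_a|\le2$, and successive entries differ by at most 2. Its weight is the product of a factor $20$ for each entry that is close at its step and a factor $1/20$ for each other entry. Let $w_j$ be the total weight of the divergences ending at $j$, with $w_0=0$.

A divergence ending at $j-1$ has at most five extensions, and so does the empty sequence. The expected new factor is at most $1/20+20/400=1/10$. Hence
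$$\mathbb E_{\alpha_j}w_j\le(w_{j-1}+1)/2.$$
We can therefore choose $\alpha_1,\alpha_2,\dots$ in turn so that $w_j\le1$ for all $j$. Dynamic programming over the last entry computes $w_j$, so this takes polynomial time.

Every divergence now has weight at most 1, so at most half of its entries are close. Consequently, if two walks agree at step $a-1$ and differ at all of the steps $a,\dots,j$, then their labels differ in at least half of these steps.

### B. The decoder

After step $j$, the decoder finds a walk $x'_0,\dots,x'_j$ whose labels disagree with the fewest received labels, again by dynamic programming. It outputs $x'_j$.

Suppose $x'_j\ne x_j$, and let $a-1$ be the last step at which $x'$ and $x$ agree. Let $e$ be the number of corrupted labels in steps $a,\dots,j$. Following $x'$ up to step $a-1$ and $x$ afterwards is also a walk. By optimality, $x'$ disagrees with at most $e$ received labels in steps $a,\dots,j$. The labels of $x$ and $x'$ therefore differ in at most $2e$ of these steps. It follows that $e\ge(j-a+1)/4$. ∎
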